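\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Scattering or blowup at all energies]{Scattering or blowup for a dense set of data at all energies for the 3d focusing cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

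\begin{abstract}
Below the ground state, every solution to the three-dimensional focusing cubic NLS either scatters or blows up in finite time. We prove that, with no restriction on mass, energy, or symmetry, this dichotomy holds for a set of data that is dense with respect to all non-endpoint scale-critical Strichartz norms. The proof steers the solution with a small potential and then replaces the potential by a random high-frequency wave.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns large solutions to the focusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=-|u|^2u,\qquad u(0)=u_0\in H^1(\R^3).
\end{equation}
The flow preserves the \emph{mass} and the \emph{energy},
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\tfrac12|\nabla u|^2-\tfrac14|u|^4\,dx,
\]
and the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ singles out $\dot H^{1/2}$ as the critical space. We work forward in time throughout. A solution is \emph{global} if it exists on $[0,\infty)$, and it \emph{scatters} if moreover $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\infty$.

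Let $Q$ be the \emph{ground state}, the positive radial decaying solution to $-\Delta Q+Q=Q^3$. Below the level of $e^{it}Q$ the dynamics are understood.

\begin{theorem}[\cite{HR, DHR, Yang}]\label{known}
Suppose $M(u_0)E(u_0)<M(Q)E(Q)$. If $\|u_0\|_{L^2}\|\nabla u_0\|_{L^2}<\|Q\|_{L^2}\|\nabla Q\|_{L^2}$, then the solution to \eqref{nls} scatters. Otherwise it blows up in finite time.
\end{theorem}

Scattering for radial data is due to Holmer and Roudenko \cite{HR}, and Dodson and Murphy \cite{DM} gave a short proof. The symmetry assumption was removed in \cite{DHR}; see also \cite{DM2}. The blowup statement in this generality is a recent theorem of Yang \cite{Yang}.

Duyckaerts and Roudenko \cite{DR1} studied the threshold itself. Nakanishi and Schlag \cite{NS} treated radial data slightly above it, where the exceptions to the dichotomy form a hypersurface. At higher energies there are criteria for special classes of data \cite{DR2, Miller}. There are also decompositions of bounded solutions into radiation and an unidentified remainder; see \cite{Tao} and, in high dimensions, \cite{Jia}. As the solitons of \eqref{nls} are expected to be unstable, the soliton resolution conjecture suggests that typical data of \emph{any} size either scatter or blow up. We prove a form of this statement.

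Call $(q,r)$ \emph{critical} if $\frac2q+\frac3r=1$ and $2<q<\infty$. Examples are $(4,6)$, $(5,5)$, and $(8,4)$. The \emph{Strichartz topology} on $H^1$ is generated by the norms
\[
\|e^{it\Delta}f\|_{L_t^qL_x^r(\R\times\R^3)},\qquad (q,r)\text{ critical}.
\]
These are the norms of the small-data and stability theory, and the set of scattering data is Strichartz-open (see Lemma~\ref{stab}). Let $\|f\|_\Sigma=\|f\|_{H^1}+\|xf\|_{L^2}$. We say that a Schwartz datum \emph{blows up stably} if all Schwartz data in some $\Sigma$-neighborhood of it lead to blowup in finite time.

\begin{theorem}\label{T}
Every nonempty Strichartz-open subset of $H^1(\R^3)$ contains a Schwartz datum that either scatters or blows up stably.
\end{theorem}

\begin{corollary}
{\upshape(i)} If all data in a Strichartz-open set lead to global solutions, then the scattering data are open and dense in that set.

{\upshape(ii)} For each $K$, the data whose solutions are global, obey $\sup_{t\ge0}\|u(t)\|_{L^4}\le K$, and do not scatter are nowhere dense in the Strichartz topology.
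\end{corollary}

Part (i) is immediate. For (ii), Lemma~\ref{stab} shows that the closure of the set in question contains neither scattering data nor blowup data.

\begin{remark}
Exceptions exist at every level $ME\geq M(Q)E(Q)$, as the Galilean boosts of $e^{it}Q$ show. Below that level Theorem~\ref{known} is stronger than Theorem~\ref{T}, and we use it in the proof.
\end{remark}

\begin{remark}
One would most like to have Theorem~\ref{T} in the norm topology of $H^1$. We do not prove this. Our perturbations oscillate rapidly, are large in $H^1$, and are not radial. The $H^1$ statement would rule out stable families of localized time-periodic solutions, which we do not know how to do. Our argument needs $q>2$, and on radial functions the endpoint norm $L_t^2L_x^\infty$ already dominates the $\dot H^{1/2}$-norm.
\end{remark}

\begin{remark}
Proposition~\ref{steer} follows the minimal counterexample method of Kenig and Merle \cite{KM}, as implemented in \cite{DHR}. In place of a rigidity theorem we use Struwe's monotonicity trick \cite{Struwe} and the analytic Morse--Sard theorem \cite{SS}. The idea that rapid or random oscillations act as an effective potential is familiar from other settings, e.g.\ \cite{CdS, HL}. Our blowup arguments build on \cite{OT} and on Yang's adaptive virial weight \cite{Yang}.
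\end{remark}

\section{Preliminaries}
We use the standard notation $\lesssim$ and $\jx=(1+|x|^2)^{1/2}$, and we set
\[
F(u)=|u|^2u,\qquad S(I)=L_t^8L_x^4(I\times\R^3),\qquad \D g(t)=i\int_0^te^{i(t-s)\Delta}g(s)\,ds.
\]
The $P_L$ are Littlewood--Paley projections with radial symbols. We fix a smooth radial cutoff $\chi\geq0$ that equals $1$ for $|x|\le1$ and vanishes for $|x|\geq2$, and we put $\Phi=|x|^{-2}*\chi$. Then $\Phi\sim\jx^{-2}$, $|x||\nabla\Phi|\lesssim\Phi$, and $\nabla\Phi(0)=0$. A \emph{free wave} is a function $e^{it\Delta}f$ with $f$ Schwartz.

\subsection{Local theory with a potential}
A \emph{control} is a nonnegative function $\mu\in C_c^\infty((0,\infty)\times\R^3)$. Its \emph{potential} is $V_\mu(t)=|x|^{-2}*\mu(t)$, which is $O(\jx^{-2})$ together with all its derivatives. As an auxiliary problem we consider
\begin{equation}\label{cnls}
(i\partial_t+\Delta)u=-F(u)-Vu,\qquad V=V_\mu.
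\end{equation}
The usual local theory \cite{Caz} applies in $H^1$ and in $\Sigma$. Solutions depend smoothly on the data and on $V\in L_t^1W_x^{1,\infty}$, Schwartz data give Schwartz solutions, mass is conserved, and
\begin{equation}\label{energy}
\tfrac{d}{dt}E(u)=\tfrac12\int V\partial_t|u|^2\,dx=\int\nabla V\cdot\Im(\bar u\nabla u)\,dx.
\end{equation}
Bounds on $\|u\|_{S(I)}$ and $\|V\|_{L_t^1W_x^{k,\infty}}$ imply $\|u\|_{L_t^\infty H_x^k}\lesssim_k\|u(0)\|_{H^k}$ on $I$. The $S$-norm diverges at a finite blowup time, and a global solution scatters if and only if $u\in S([0,\infty))$.

The dispersive estimate and the Hardy--Littlewood--Sobolev inequality give $\|\D g\|_S\lesssim\|g\|_{L_t^{8/3}L_x^{4/3}}$. The usual subdivision of the time interval then yields the following.

\begin{lemma}[Stability]\label{stab}
Let $I=[0,T)$ with $T\le\infty$, and let $f\in H^1$. Suppose that on $I$,
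\[
\tilde u=e^{it\Delta}f+\D(F(\tilde u)+V\tilde u)+e,\qquad \|\tilde u\|_{S(I)}+\|V\|_{L_t^4L_x^2}\le A.
\]
If $\|e\|_{S(I)}$ is small enough depending on $A$, then the solution $u$ to \eqref{cnls} with data $f$ exists on $I$, and $\|u-\tilde u\|_{S(I)}\lesssim_A\|e\|_{S(I)}$.
\end{lemma}

Despite the sign condition on $\mu$, controls can approximate any force $\nabla a$.

\begin{lemma}\label{approx}
For real $a\in C_c^\infty((0,T)\times\R^3)$ there are controls $\mu_R$, supported in $t<T$, such that $\nabla V_{\mu_R}\to\nabla a$ boundedly and pointwise as $R\to\infty$.
\end{lemma}

\begin{proof}
Write $a=|x|^{-2}*\nu$ with $\nu=c|\nabla|a$, so that $\nu$ and its derivatives are $O(\jx^{-4})$. Choose $\theta\in C_c^\infty(0,T)$ with $\theta(t)\geq|\nu(t,x)|$, and let $\mu_R=\chi(x/R)(\nu+\theta)$. Then $\nabla V_{\mu_R}=\nabla a+\theta(t)(\nabla\Phi)(x/R)+o(1)$ uniformly.
\end{proof}

\subsection{Variational analysis}
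A \emph{soliton} is a nonzero, possibly complex-valued, critical point $\phi\in H^1$ of $E+\frac\omega2M$ for some $\omega\in\R$. The Pohozaev identities read
\begin{equation}\label{poho}
\|\nabla\phi\|_{L^2}^2=\tfrac34\|\phi\|_{L^4}^4=3\omega M(\phi).
\end{equation}
Thus $\omega>0$, and $\phi$ is Schwartz by standard elliptic theory.

\begin{lemma}[Solitons]\label{sol}
{\upshape(i)} If $u\neq0$ solves \eqref{nls} on $[0,\infty)$ and $|u|$ is independent of $t$, then $u_0$ is a soliton.

{\upshape(ii)} The product $ME$ takes only countably many values on solitons.
\end{lemma}

\begin{proof}
(i) We have $u(t)=e^{-itH}u_0$ with $H=-\Delta-|u_0|^2$. No mass escapes to infinity, so $u_0$ lies in the pure point subspace by the RAGE theorem \cite{RS}. As $|u_0|^2\in L^{3/2}$, the operator $H$ has finitely many negative eigenvalues \cite{RS} and no positive ones \cite{IJ}. Thus $u=\sum_{k=1}^ne^{i\omega_kt}\psi_k$ with $\omega_1<\dots<\omega_n$ and nonzero eigenfunctions $\psi_k\in H^2$. In particular, $u_0$ is bounded. If $n>1$, the highest frequency of $|u|^2$ gives $\psi_n\bar\psi_1=0$. Then $\psi_1$ vanishes on an open set, contradicting unique continuation.

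(ii) By scaling we may take $\omega=1$. Then $ME=\frac12\mathcal A^2$ on solitons, where $\mathcal A=E+\frac12M$. Now $\mathcal A$ is a real polynomial on $H^1$ whose Hessian is a compact perturbation of the identity. By Lyapunov--Schmidt reduction, its critical values near a given critical point are those of a real-analytic function of finitely many variables. Locally there are finitely many of these \cite{SS}, and $H^1$ is separable.
\end{proof}

The next lemma relies on the equation being mass-supercritical.

\begin{lemma}[Lowering the energy of a soliton]\label{saddle}
For every soliton $\phi$ there is a control $\mu$, supported in $t<1$, such that the solution $u_\eta$ with data $\phi$ and control $\eta\mu$ satisfies $E(u_\eta(1))<E(\phi)$ for all small $\eta>0$.
\end{lemma}

\begin{proof}
Let $\LL$ be the Hessian of $E+\frac\omega2M$ at $\phi$, and let $U(t)$ be the real-linear group on $H^1$ generated by $-i\LL$. Then $u_\eta(1)=e^{i\omega}(\phi+\eta h_V+o(\eta))$ in $H^1$, where
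\[
h_V=\int_0^1U(1-s)\,iV(s)\phi\,ds.
\]
Since mass is conserved, $E(u_\eta(1))-E(\phi)=\frac12\eta^2\langle\LL h_V,h_V\rangle+o(\eta^2)$. Adding a function of $t$ to $V$ changes $h_V$ by a multiple of $i\phi\in\ker\LL$. By Lemma~\ref{approx}, it therefore suffices to find a real $a\in C_c^\infty((0,1)\times\R^3)$ with $\langle\LL h_a,h_a\rangle<0$.

Take $a=\alpha'(t)b(x)$. As $-i\LL(ib\phi)=-2\nabla b\cdot\nabla\phi-\phi\Delta b$, an integration by parts gives
\[
h_a=-\int_0^1\alpha(s)U(1-s)(2\nabla b\cdot\nabla\phi+\phi\Delta b)\,ds.
\]
Let $\alpha$ approach a unit mass at $s=1$, and let $b=-\frac14|x|^2\chi(x/R)$ with $R\to\infty$. Then $h_a\to\Lambda\phi:=x\cdot\nabla\phi+\frac32\phi$ in $H^1$. Finally, by \eqref{poho},
\[
\langle\LL\Lambda\phi,\Lambda\phi\rangle=\tfrac{d^2}{d\lambda^2}E(\lambda^{3/2}\phi(\lambda\cdot))\big|_{\lambda=1}=-\|\nabla\phi\|_{L^2}^2<0.\qedhere
\]
\end{proof}

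To measure concentration at scale $\lambda$ we set
\[
\Phi_\lambda=\lambda^{-2}\Phi(\cdot/\lambda),\qquad\Theta_\lambda(f)=\max_x\,(\Phi_\lambda*|f|^2)(x).
\]
Hardy's inequality gives $\Theta_\lambda(f)\lesssim\|\nabla f\|_{L^2}^2$ uniformly in $\lambda$.

\begin{lemma}[Concentration]\label{conc}
There is an absolute constant $c_1>0$ with the following property. If $M(f),E(f)\le A$ and $\|f\|_{L^4}$ is large enough depending on $A$ and $\lambda_0$, then $\lambda\Theta_\lambda(f)\geq c_1$ for some $\lambda\le\lambda_0$.
\end{lemma}

\begin{proof}
Fix a dyadic $L_0\geq\lambda_0^{-1}$ and let $g=P_{>L_0}f$. By the energy bound and Bernstein's inequality, $\|g\|_{L^4}^2\gtrsim\|\nabla f\|_{L^2}$. The refined inequality $\|g\|_{L^4}^2\lesssim\|\nabla g\|_{L^2}\sup_LL^{-1}\|P_Lg\|_{L^\infty}$ of \cite{GMO} then gives $L\geq L_0$ with $\|P_Lf\|_{L^\infty}\gtrsim L$. By Cauchy--Schwarz, $\|P_Lf\|_{L^\infty}^2\lesssim L\,\Theta_{1/L}(f)$.
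\end{proof}

\subsection{Virial estimates and blowup criteria}
Define
\[
W(f)=\|\jx f\|_{L^2}^2,\quad P(f)=\Im\int\bar f\,x\cdot\nabla f\,dx,\quad Y(f)=\|\nabla f\|_{L^2}^2+\|f\|_{L^4}^4.
\]
Schwartz solutions to \eqref{cnls} satisfy $\frac d{dt}W=4P$ and
\begin{equation}\label{virial}
\tfrac d{dt}P=2\|\nabla u\|_{L^2}^2-\tfrac32\|u\|_{L^4}^4+\int x\cdot\nabla V|u|^2\le5E-\tfrac14Y+\int x\cdot\nabla V|u|^2.
\end{equation}
When the variance is not under control, we use Yang's bounded weight instead.

\begin{lemma}[Adaptive virial estimate, \cite{Yang}]\label{yang}
Each nonzero Schwartz function $f$ determines a $1$-Lipschitz vector field $\Gamma_f$ with $|\Gamma_f|\lesssim M(f)$ such that $J(f):=\Im\int\bar f\,\Gamma_f\cdot\nabla f\,dx$ is locally absolutely continuous along Schwartz solutions to \eqref{cnls}, with
\begin{equation}\label{Jvirial}
\tfrac d{dt}J\le5E-\tfrac14Y+\int\Gamma_u\cdot\nabla V|u|^2.
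\end{equation}
\end{lemma}

\begin{proof}
Let $m(x_k)$ and $p(x_k)$ be the integrals of $|u|^2$ and $\Im(\bar u\partial_ku)$ over the other two variables. Given $0<e\theta_0<\theta_1$, \cite[Lemma~2.3]{Yang} constructs from $m$ a function $G_k(x_k)$ with $0\le G_k\le M/\theta_0$, $0\le G_k'\le1$, $G_k'=1$ on $\{m\geq\theta_1\}$, and
\[
\Bigl|\int G_k''m'\,dx_k\Bigr|\lesssim\frac{\|\partial_ku\|_{L^2}^2}{\log(\theta_1/\theta_0)}.
\]
This function is an average of $L^2$-projections of positive multiples of $\mathcal F=\int_{-\infty}^{x_k}m$ onto fixed convex sets. Hence $\mathcal F\mapsto G_k$ is Lipschitz and monotone in $L^2$. The identity $\partial_t\mathcal F=-2p$ is unaffected by $V$, so $\int p\,\partial_tG_k\le0$ as in \cite[Lemma~3.1]{Yang}. The momentum identity now gives
\[
\tfrac d{dt}\int G_kp\,dx_k\le\int G_k'\bigl(2|\partial_ku|^2-\tfrac12|u|^4\bigr)+G_k\partial_kV|u|^2\,dx+\tfrac12\int G_k''m'\,dx_k.
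\]
By the two-dimensional Gagliardo--Nirenberg inequality, $\int_{m<\theta_1}|u|^4\lesssim\theta_1\|\nabla u\|_{L^2}^2$. Set $\Gamma_u=(G_1,G_2,G_3)$ and sum over $k$. Choosing $\theta_1$ and then $\theta_0$ small, the total error is at most $\frac14\|\nabla u\|_{L^2}^2$, which gives \eqref{Jvirial}.
\end{proof}

We also need virial identities that ignore a distant free wave of large energy. Set
\[
\|Z\|_{*,I}=\sup_{t\in I}\sum_{k=0}^2\|\jx^{1-k}\nabla^kZ(t)\|_{L^\infty}.
\]
Suppose $v$ is a Schwartz solution to \eqref{cnls} and $Z$ is a free wave with $\|Z\|_{*,I}\le\kappa\le1$. Then $Z$ is $O(\kappa)$ in $W^{1,\infty}$, while $F(Z)$ and $VZ$ are $O(\kappa)$ in $\Sigma$. Hence the local theory in $H^1$ and $\Sigma$ applies to the equation for $h=v-Z$, which is an $O(\kappa)$ perturbation of \eqref{cnls}. We define
\[
\E=\int\tfrac12|\nabla h|^2-\tfrac14(|v|^4-|Z|^4)\,dx.
\]

\begin{lemma}[Perturbed virial identities]\label{pert}
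Let $V=0$, and evaluate $W,P,Y$ at $h$. Then on $I$, each of
\[
\E-E(h),\qquad\tfrac d{dt}\E,\qquad\tfrac d{dt}W-4P,\qquad\tfrac d{dt}P-2\|\nabla h\|_{L^2}^2+\tfrac32\|h\|_{L^4}^4
\]
is $O(\kappa W^{1/2}(1+Y)^{1/2})$.
\end{lemma}

\begin{proof}
Let $\mathcal R=F(v)-F(h)$ and $\Psi=\frac14(|v|^4-|h|^4-|Z|^4)$. The four quantities equal
\begin{gather*}
-\int\Psi,\qquad-\Re\int\overline{(F(v)-F(Z))}\,\partial_tZ,\\
-2\Im\int\jx^2\bar h\mathcal R,\qquad-\Re\int\bar{\mathcal R}(2x\cdot\nabla h+3h).
\end{gather*}
In the last one we substitute $\Re(\bar{\mathcal R}\nabla h)=\nabla\Psi-\Re(\overline{(F(v)-F(Z))}\nabla Z)$ and integrate by parts. Now $|\mathcal R|\lesssim|h|^2|Z|+|Z|^3$, $|F(v)-F(Z)|\lesssim|h|^3+|h||Z|^2$, and $|\partial_tZ|=|\Delta Z|$. Thus all four quantities are bounded by a multiple of $\kappa\int\jx|h|^3+\jx^{-1}|h|\,dx$, and Cauchy--Schwarz finishes the proof.
\end{proof}

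\begin{lemma}[Blowup criteria]\label{crit}
There is an absolute constant $\kappa_0>0$, and for each $A\geq1$ a number $D_*(A)$, such that a Schwartz solution $v$ to \eqref{nls} blows up in finite time if one of the following holds at some time $t_0$.
\begin{enumerate}
\item[(i)] $M(v),E(v)\le A$ and $J(v)\le-D_*(A)$.
\item[(ii)] $W(h),\E\le A$ and $P(h)\le-D_*(A)$, where $h=v-Z$ and $\|Z\|_{*,[t_0,t_0+1]}\le\kappa_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), $J^2\lesssim M^3Y$, so \eqref{Jvirial} gives $\frac d{dt}J\le5A-cA^{-3}J^2$.

In case (ii), let $p=-P(h)$, $p_0=p(t_0)$, and $s=(p/p_0)^{1/2}$. We make the bootstrap assumptions $s\geq\frac12$ and $W,\E\le2As$. Then $Y\geq p^2/W\geq p_0^2s^3/(2A)$, which is much larger than $As$ if $D_*$ is large. Lemma~\ref{pert} gives $p'\geq Y/8$, and also
\[
W',\ \E'\le C\kappa_0(WY)^{1/2}\le C\kappa_0WY/p\le32C\kappa_0As'.
\]
For small $\kappa_0$ we get $s\geq1$ and $W,\E\le As$, which closes the bootstrap. Hence $s'\geq p_0s^2/(32A)$, and $s$ diverges before time $t_0+1$.
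\end{proof}

\section{Proof of Theorem~\ref{T}}
By interpolation, it suffices to prove density for the norm
\[
\|z\|_X=\|z\|_{L_t^{q_1}L_x^{r_1}}+\|z\|_{L_t^{q_2}L_x^{r_2}},
\]
where $(q_1,r_1)$ and $(q_2,r_2)$ are fixed critical pairs with $q_1\le4\le q_2$. The \emph{cost} of a control is
\[
c(\mu)=\sum_{i=1}^2\int\|\mu(t)\|_{L^1\cap L^\infty}^{q_i/2}\,dt.
\]
By Young's inequality, $\|V_\mu^{1/2}\|_X\to0$ as $c(\mu)\to0$, and $\int\|V_\mu\|_{L^\infty}^2\,dt\lesssim c(\mu)$. Since $q_i>2$, we have $c(\eta\mu)=o(\eta)$ as $\eta\to0$.

Fix $K>0$. We call $f\in H^1$ \emph{$\eps$-steerable} if there are a control $\mu$ and a \emph{terminal time} $t_*\in[0,\infty]$ such that the solution to \eqref{cnls} with data $f$ obeys
\[
c(\mu)<\eps,\qquad\|u\|_{S([0,t_*))}<\infty,\qquad\sup_{0\le t<t_*}E(u(t))<E(f)+\eps,
\]
and either $t_*=\infty$ (so that $u$ scatters) or $\|u(t_*)\|_{L^4}>K$.

\begin{proposition}[Steering]\label{steer}
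For all $K,\eps>0$, every $f\in H^1$ is $\eps$-steerable.
\end{proposition}

The next proposition trades a potential for a change in the initial data.

\begin{proposition}[Realization]\label{real}
Let $w$ be a Schwartz solution to \eqref{cnls} on $[0,T]$ whose control has time support in an interval $I\subset(0,T)$. Let $T_1>T$ and $\kappa>0$. There are free waves $z,Z$ such that the solution $v$ to \eqref{nls} with data $w(0)+z(0)$ exists on $[0,T]$, and
\begin{gather*}
\|z\|_{L_t^{q_i}L_x^{r_i}}\le C_0\|V^{1/2}\|_{L_t^{q_i}L_x^{r_i}}\qquad(i=1,2),\\
\|z\|_{X(\R\setminus I)}+\|v(T)-w(T)-Z(T)\|_\Sigma+\|Z\|_{*,[T,T_1]}+\|Z\|_{S([T,\infty))}\le\kappa.
\end{gather*}
Here $C_0$ depends only on $q_1$ and $q_2$.
\end{proposition}

The last proposition turns a large $L^4$-norm into blowup.

\begin{proposition}[Forcing blowup]\label{force}
Given $A\geq1$ and $\eps>0$, there is $K$ with the following property. Let $w$ be a Schwartz solution to \eqref{cnls} on $[0,t_0]$ with control $\mu$ supported in $t<t_0$. Suppose that $M(w),E(w(t_0))\le A$ and $\|w(t_0)\|_{L^4}\geq K$.
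\begin{enumerate}
\item[(i)] If $J(w(t_0))\le A$, there is a control $\mu'$ with $\|V_{\mu'}^{1/2}\|_X<\eps$ such that the solution with data $w(0)$ and control $\mu+\mu'$ blows up at a finite time, after this control has ended.
\item[(ii)] If $W(w(t_0)),P(w(t_0))\le A$, there is a free wave $z$ with $\|z\|_X<C_0\|V_\mu^{1/2}\|_X+\eps$ such that $w(0)+z(0)$ blows up stably under \eqref{nls}.
\end{enumerate}
\end{proposition}

We first deduce the theorem from these three statements.

\begin{proof}[Proof of Theorem~\ref{T}]
It suffices to approximate a nonzero Schwartz function $f$. Let $0<\eps<1$, and apply Proposition~\ref{steer} with $K$ to be chosen, obtaining a solution $w$. If $w$ scatters, we apply Proposition~\ref{real} with $T$ beyond the support of the control. For small $\kappa$, Lemma~\ref{stab} on $[T,\infty)$ shows that $v$ scatters.

Otherwise $\|w(t_0)\|_{L^4}>K$ at the terminal time $t_0$, which is positive if $K$ is large. By continuous dependence, we may cut off the control just before $t_0$. Integrating by parts,
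\[
\int\Gamma_w\cdot\nabla V|w|^2\lesssim_f\|V\|_{L^\infty}(1+\|\nabla w\|_{L^2}).
\]
Thus \eqref{Jvirial} gives $\frac d{dt}J\le C-cJ^2+C\|V\|_{L^\infty}^2$ on $[0,t_0]$, with constants depending only on $f$. It follows that $M,E,J\le A$ at time $t_0$, where $A=A(f)$ is independent of $K$.

We may therefore take $K$ from Proposition~\ref{force} and apply part (i). This gives a solution to \eqref{cnls} with data $f$ and a small potential that blows up after the control has ended. Near the blowup time its energy is constant and its $L^4$-norm diverges, while $P$ and $W$ stay bounded above by \eqref{virial}. Part (ii), applied with a new value of $A$ at a time close to the blowup time, gives a datum that blows up stably.

In both cases the datum is $f+z(0)$, with $\|z\|_X\to0$ as $\eps\to0$.
\end{proof}

\subsection{Steering}

\begin{proof}[Proof of Proposition~\ref{steer}]
Suppose $f$ is not $\eps_0$-steerable. For $0<\eps\le\eps_0$, let $\B_\eps$ be the set of $g\in H^1$ that are not $\eps$-steerable and satisfy $M(g)\le M(f)$ and $E(g)\le E(f)$. The function
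\[
m(\eps)=\inf_{g\in\B_\eps}M(g)E(g)
\]
is finite and nondecreasing. Taking $\mu=0$, we see that data in $\B_\eps$ give global non-scattering solutions to \eqref{nls} with $\|u(t)\|_{L^4}\le K$. By Theorem~\ref{known}, $m_0:=m(0+)\geq M(Q)E(Q)>0$. Decreasing $\eps_0$, we may assume $m(\eps_0)<2m_0$.

\emph{Step 1: the infimum is attained.} A minimizing sequence $f_n\in\B_\eps$ is bounded in $H^1$. Along a subsequence we have the profile decomposition \cite[Section~2]{DHR}
\[
f_n=\sum_{j\le\ell}e^{-it_n^j\Delta}\psi^j(\cdot-x_n^j)+r_n^\ell.
\]
Here $|t_n^j-t_n^k|+|x_n^j-x_n^k|\to\infty$ for $j\neq k$, and each sequence $t_n^j$ is zero or tends to $\pm\infty$. The mass, kinetic energy, and energy decouple. Moreover, $e^{it\Delta}r_n^\ell\to0$ in $S(\R)\cap L_t^\infty L_x^4$ as $n\to\infty$ and then $\ell\to\infty$.

Profiles with $t_n^j\to-\infty$ have nonnegative limiting energy, and their free evolutions tend to zero in $S([0,\infty))$. We discard them. If $t_n^j\to+\infty$, we shift $t_n^j$ by a constant so that the solution to \eqref{nls} scattering backward to $\psi^j$ exists on $(-\infty,0]$, and we let $g^j$ be its value at time $0$. Then $E(g^j)=\frac12\|\nabla\psi^j\|_{L^2}^2$. If $t_n^j=0$, let $g^j=\psi^j$. This is a weak limit of translates of $f_n$, so passing to the weak limit in \eqref{nls} shows that its solution is global. Hence $E(g^j)\geq0$ by Theorem~\ref{known}. By decoupling, $M(g^j)\le M(f)$, $E(g^j)\le E(f)$, and
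\[
\sum_jM(g^j)E(g^j)\le m(\eps)<2m_0.
\]
Thus all the $g^j$, with at most one exception $g^1$, are $\delta$-steerable for every $\delta>0$. It suffices to show that $g^1\in\B_\eps$.

Suppose instead that $g^1$ is $\eps$-steerable. All but finitely many $g^j$ are small and scatter without a control. We steer $g^1$ with parameter $\eps$ and the finitely many remaining profiles with a very small parameter $\delta$. Let $\mu^j$, $u^j$, $t_*^j$ be the controls, solutions, and terminal times, with $u^j$ extended to negative times if $t_n^j\to\infty$. A subscript $n$ will denote translation by $(t_n^j,x_n^j)$. Set
\[
\mu_n=\sum_j\mu_n^j,\qquad T_n=\min_j\,(t_n^j+t_*^j).
\]
For small $\delta$ we have $c(\mu_n)<\eps$. Let $u_n$ be the solution with data $f_n$ and control $\mu_n$.

For $j\neq k$, orthogonality gives $u_n^ju_n^k\to0$ in $L_t^4L_x^2$ and $V_n^ju_n^k\to0$ in $L_t^{8/3}L_x^{4/3}$ on $[0,T_n)$. Also $\sum_j\|u^j\|_S^2<\infty$, by the small-data theory. So Lemma~\ref{stab} applies to $\tilde u=\sum_{j\le\ell}u_n^j$, with a bound independent of $\ell$ and an error that vanishes as $n\to\infty$ and then $\ell\to\infty$. It follows that $u_n$ is bounded in $S$, and hence in $L_t^\infty H_x^1$, on $[0,T_n)$. It also follows that
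\[
u_n(t+t_n^j,\cdot+x_n^j)\rightharpoonup u^j(t)\quad\text{in }H^1,
\]
uniformly for bounded $t\geq0$ with $t+t_n^j\le T_n$.

If $T_n<\infty$, weak lower semicontinuity gives $\|u_n(T_n)\|_{L^4}>K$ for large $n$. By \eqref{energy}, Rellich's theorem, and the decay of $\nabla V^j$,
\[
\sup_{t<T_n}E(u_n(t))-E(f_n)\le\sum_j\sup_{0\le t\le t_*^j}\bigl[E(u^j(t))-E(g^j)\bigr]+o(1).
\]
The right-hand side is less than $\eps$ for small $\delta$ and large $n$. Thus $f_n$ is $\eps$-steerable, a contradiction.

\emph{Step 2: for almost every $\eps$, minimizers are solitons.} Let $g\in\B_\eps$ be a minimizer and $\mu$ a control supported in $t<T$. Let $u_\eta$ be the solution with data $g$ and control $\eta\mu$. If $\eta$ is small and $E(u_\eta(T))\le E(g)$, then $u_\eta(T)\in\B_{\eps-c(\eta\mu)}$, since otherwise we could steer $g$ by concatenating controls. In that case
\begin{equation}\label{dpp}
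m(\eps-c(\eta\mu))\le M(g)E(u_\eta(T)).
\end{equation}
Writing $u$ for the solution without a control, \eqref{energy} gives
\[
E(u_\eta(T))=E(g)+\eta\iint\nabla V_\mu\cdot\Im(\bar u\nabla u)\,dx\,dt+o(\eta).
\]

The monotone function $m$ has a finite derivative at almost every $\eps$. At such a point the left-hand side of \eqref{dpp} equals $M(g)E(g)+o(\eta)$. Hence the double integral is nonnegative for every control. Applying Lemma~\ref{approx} to $\pm a$, we find $\nabla\cdot\Im(\bar u\nabla u)=0$. Thus $|u|$ is independent of $t$, and $g$ is a soliton by Lemma~\ref{sol}(i).

\emph{Step 3: conclusion.} For $\eps$ as in Step~2, Lemma~\ref{saddle} and \eqref{dpp} show that $m(\eps')<m(\eps)$ for all $\eps'<\eps$. So $m$ is injective on an uncountable set, and its values there are values of $ME$ on solitons. This contradicts Lemma~\ref{sol}(ii).
\end{proof}

\subsection{Realizing a potential by a random wave}
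In this subsection constants may depend on the controls, $w$, $T$, and $T_1$. Let $k_L(t,x)$ be the kernel of $e^{it\Delta}P_L$. By stationary phase, $|\nabla^jk_L|\lesssim L^{3+j}\langle L^2t\rangle^{-3/2}$, and $k_L$ decays rapidly in $(L^2t,Lx)$ outside the region $\frac12L|t|\le|x|\le8L|t|$. Writing $k_L$ as a radial Fourier integral and using Plancherel's theorem in $t$ gives the first of the relations
\begin{equation}\label{kernel}
\int|k_L|^2\,dt=\frac{c_0L^2}{|x|^2}\bigl(1+O(\langle Lx\rangle^{-2})\bigr),\qquad\int|t||k_L|^2\,dt\lesssim\frac L{|x|}.
\end{equation}
The second follows from the pointwise bounds.

Fix a small absolute constant $\gamma>0$, and let $N\to\infty$. We write $a\lessapprox b$ if $a\lesssim N^{C\gamma}b$ for an absolute constant $C$. A quantity is \emph{negligible} if it is smaller than every power of $N^{-1}\jx^{-1}$. Let $\mathcal I$ be the set of dyadic $L\in[N^{1-\gamma},N]$, so that $\#\mathcal I\sim\log N$. Let $\xi_L$ be independent complex white noises on $\R\times\R^3$, and define
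\[
z=\frac1{\sqrt{2c_0\#\mathcal I}}\sum_{L\in\mathcal I}L^{-1}k_L*(\sqrt\mu\,\xi_L),
\]
where the convolution is in space and time. This is a circular Gaussian field, and it is almost surely a free wave. Its variance $\sigma=\EE|z|^2$ is the average over $L\in\mathcal I$ of $(2c_0L^2)^{-1}|k_L|^2*\mu$. By \eqref{kernel},
\begin{equation}\label{sigma}
|\nabla^j\sigma|\lesssim_j\jx^{-2},\qquad|2\sigma-V|\lessapprox N^{-1}.
\end{equation}

For $t\notin(0,T)$ we also have $\sigma\lessapprox N^{-2}\langle t\rangle^{-3}$. If $(q,r)$ is critical, then
\begin{equation}\label{min}
\|\min\{\jx^{-2},b\}\|_{L_x^{r/2}}^{q/2}\lesssim b.
\end{equation}
Hence $2\sigma\to V$ in $L_t^{q/2}L_x^{r/2}$. Moreover, Minkowski's inequality and Gaussian moments give, on any set of times and with a constant depending only on $q$,
\begin{equation}\label{khin}
\EE\|z\|_{L_t^qL_x^r}\lesssim\|\sigma^{1/2}\|_{L_t^qL_x^r}.
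\end{equation}

All random fields below are polynomials of degree at most three in $z,\bar z$, or linear functionals of these. Their moments are therefore controlled by their second moments \cite[Theorem~5.10]{Janson}. On $[0,T_1]$ their derivatives are polynomially bounded in $N$, and they are negligible for $|x|\geq N^{1+\gamma}$. We may thus take a union bound over a net of $N^{O(1)}$ points. With probability tending to $1$, the pointwise bounds we obtain for their standard deviations then hold for the fields themselves, up to a factor $N^\gamma$. For Gaussian fields a factor $C\sqrt{\log N}$ suffices. We use this without further comment; for example, $|z|\lessapprox\jx^{-1}$.

On $[T,T_1]$, the $L$-th summand of $z$ is negligible unless $|x|\sim L$. Hence $\EE|\nabla^kz|^2\lesssim(\log N)^{-1}\jx^{2k-2}$. With probability tending to $1$ we conclude that
\begin{equation}\label{zstar}
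\|z\|_{*,[T,T_1]}\le C_\mu,\quad\text{and $z$ is negligible on $[T,T_1]\times\{|x|\le N^{1/2}\}$.}
\end{equation}
The sum over $\log N$ frequencies serves only to cancel the factor $\sqrt{\log N}$ here.

\begin{lemma}\label{one}
Let $\mu,\mu'$ be controls supported in $t<T$, with potentials $V,V'$, and let $z$ be built from $\mu$. Let $w$ be a Schwartz solution on $[0,T]$ with potential $V+V'$. With probability tending to $1$, the solution $v$ with potential $V'$ and data $w(0)+z(0)$ exists on $[0,T]$, and there is a free wave $Z$ such that
\[
\|v(T)-w(T)-Z(T)\|_\Sigma+\|Z-z\|_{*,[T,T_1]}+\|Z\|_{S([T,\infty))}=o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the oscillatory terms.} We have $F(w+z)+V'z=F(w)+2\sigma w+G$, where
\[
G=(2|w|^2+2\sigma+V')z+w^2\bar z+2w(|z|^2-\sigma)+\bar wz^2+(|z|^2-2\sigma)z.
\]
The local smoothing estimate $\|\jx^{-1/2-\gamma}e^{it\Delta}P_Lf\|_{L_{t,x}^2}\lesssim L^{-1/2}\|f\|_{L^2}$ of \cite{CS} and its dual show that
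\[
\EE\Bigl|\iint zg\Bigr|^2\lessapprox N^{-4}\|\jx^{1/2+\gamma}g\|_{L_{t,x}^2}^2
\]
for deterministic $g$. By Wick's formula, the covariances of $|z|^2-\sigma$, $z^2$, and $(|z|^2-2\sigma)z$ are constant multiples of those of $z_1\bar z_2$, $z_1z_2$, and $z_1z_2\bar z_3$, where the $z_j$ are independent copies of $z$. Conditioning on $z_2,z_3$ and using \eqref{sigma}, we obtain
\begin{equation}\label{cov}
\EE\Bigl|\iint Gg\Bigr|^2\lessapprox N^{-4}\|\jx^{-3/2+\gamma}g\|_{L_{t,x}^2}^2.
\end{equation}

Let $R=N^{3/4}$, and fix $T'<T$ beyond the time support of $\mu$. Put
\[
G_1=1_{[0,T']}(t)P_{\le32N}[\chi(x/R)G],\qquad G_2=G-G_1,\qquad y=\D G_1.
\]
The coefficients in $G$ have uniformly bounded derivatives, so $P_{>32N}[\chi(x/R)G]$ is negligible. Also, $z$ is negligible for $t\in[T',T]$ and $|x|\le2R$. Hence $|G_2|\lessapprox(R+|x|)^{-3}$ on $[0,T]$.

Split $y$ into Littlewood--Paley pieces $y_L$ with $1\le L\lesssim N$. The piece $y_1$ contains all low frequencies, and its kernel obeys the upper bounds that we use. Taking $g$ in \eqref{cov} to be the truncated kernel gives
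\[
\EE|\nabla^ky_L(t,x)|^2\lessapprox N^{-4}\int_0^{T'}\!\!\int_{|x'|\le2R}|\nabla^kk_L(t-s,x-x')|^2\langle x'\rangle^{-3}\,dx'\,ds.
\]
By \eqref{kernel} and the dispersive bound,
\begin{equation}\label{y}
\EE|y|^2\lessapprox N^{-2}\jx^{-2}\quad(t\geq0),\qquad\EE|\nabla^ky_L|^2\lessapprox N^{-4}L^{2k}t^{-3}\quad(t\geq T).
\end{equation}
On $[T,T_1]$, the field $y$ is negligible for $|x|\geq N^{1+\gamma}$. If $L>N^{7/8}$, then $y_L$ is also negligible for $|x|\le R$. Therefore $\|y\|_{*,[T,T_1]}\lessapprox N^{-1/4}$.

Let $Z$ be the free wave equal to $z+y$ for $t\geq T'$. For $t\geq T$ we have $\EE|Z|^2\lessapprox\min\{\jx^{-2},N^{-2}t^{-3}\}$. By \eqref{min}, $\EE\|Z\|_{S([T,\infty))}\to0$.

\emph{Step 2: the remainder.} We now work on $[0,T]$. By \eqref{khin}, it suffices to argue on the event $\|z\|_S\le A$ for an arbitrary fixed $A$. The function $w+z$ solves the equation for $v$ up to the error $e=-y-\D(G_2+(2\sigma-V)w)$, and
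\[
\|e\|_S\lessapprox N^{-1}+\|(R+|x|)^{-3}\|_{L^{4/3}}\lesssim N^{-9/16}.
\]
By Lemma~\ref{stab}, $v$ exists and $d=v-w-z$ satisfies $\|d\|_S\lessapprox N^{-9/16}$. It remains to show that $\varrho=d-y$ tends to zero in $\Sigma$. We have $\varrho(0)=0$ and
\[
-(i\partial_t+\Delta)\varrho=G_2+(2\sigma-V)w+\mathcal N,\qquad\mathcal N=F(v)-F(w+z)+V'd.
\]

Note that $|\mathcal N|\lessapprox\jx^{-2}|d|+|d|^3$, and split $\mathcal N$ into two parts accordingly. To the first part and to $(2\sigma-V)w$ we apply the dual local smoothing estimate $\|\D g\|_{L_t^\infty H_x^{1/2}}\lesssim\|\jx g\|_{L_{t,x}^2}$. We estimate the second part in $L_t^{8/5}L_x^{4/3}$ and $G_2$ in $L_t^1L_x^2$. This gives $\varrho=\varrho_1+\varrho_2$ with
\[
\|\varrho_1\|_{L_t^\infty H_x^{1/2}}\lessapprox N^{-9/16},\qquad\|\varrho_2\|_{L_t^\infty L_x^2}\lessapprox N^{-9/8}.
\]
By persistence of regularity, $\|\varrho\|_{L_t^\infty H_x^{61}}\lesssim N^{62}$. Splitting at frequency $N^{21/20}$, we get
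\[
\|\varrho\|_{L_t^\infty H_x^1}\lessapprox N^{\frac{21}{40}-\frac9{16}}+N^{\frac{21}{20}-\frac98}+N^{-1}\lesssim N^{-3/80}.
\]

For the weighted norm, \eqref{y} gives $|\mathcal N-F(\varrho)|\lessapprox\jx^{-1}|\varrho|^2+\jx^{-2}(|\varrho|+|y|)$. Since $\Im(\bar\varrho F(\varrho))=0$,
\[
\tfrac d{dt}\|x\varrho\|_{L^2}\lessapprox\|\varrho\|_{H^1}+\|\varrho\|_{L^4}^2+\|\jx^{-1}y\|_{L^2}+\|xG_2\|_{L^2}+N^{-1}\lessapprox N^{-3/80}.
\]
For small $\gamma$, all of these bounds tend to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{real}]
We may assume $\mu\neq0$. Choose an integer $n$ with $C_\mu/\sqrt n\le\kappa/2$. We apply Lemma~\ref{one} $n$ times. At stage $j$ we trade the control $\mu/n$ for an independent wave $z^j$ with parameter $N_j$, and keep $\mu'=(1-\frac jn)\mu$. Conditionally on the earlier stages, the conclusions hold with probability tending to $1$ as $N_j\to\infty$. So we can choose deterministic $N_1\ll\dots\ll N_n$ for which all stages succeed, with arbitrarily small errors, with probability at least $\frac34$.

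Let $z=\sum z^j$ and $Z=\sum Z^j$. By \eqref{zstar} and Lemma~\ref{one}, $\|Z^j\|_{*,[T,T_1]}\le C_\mu/\sqrt n+o(1)$, and the contribution of any bounded set to this norm vanishes as $N_j\to\infty$. The earlier waves decay at spatial infinity, so $\|Z\|_{*,[T,T_1]}\le\kappa/2+o(1)$. Finally, $z$ is Gaussian, and its variance is arbitrarily close to $V/2$ in $L_t^{q_i/2}L_x^{r_i/2}$. By \eqref{khin} and Markov's inequality, the required bounds on $z$ hold with probability at least $\frac12$.
\end{proof}

\subsection{Forcing blowup}
Lemma~\ref{conc} provides a bubble at a small scale $\lambda$. We follow it with a potential well of relative strength $\lambda$, which makes a modified energy negative. The virial estimate then limits the time for which the well is needed.

\begin{proof}[Proof of Proposition~\ref{force}]
We prove both parts at once, by contradiction. If (i) fails, then every solution whose additional control has the allowed size, and which survives that control, is global. If (ii) fails, then every Schwartz datum in the allowed ball can be made global by an arbitrarily small change in $\Sigma$. We check in Step~3 that we never leave these classes.

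Set
\[
A'=A+1+32(A+1)^2,\qquad D_1=8(A+1+D_*(A')),\qquad T_1=t_0+D_1+2.
\]
Let $\lambda_0$ be small depending on $A$ and $\eps$, and take $K$ from Lemma~\ref{conc}. Thus $\lambda\Theta_\lambda(w(t_0))\geq c_1$ for some $\lambda\le\lambda_0$. We next choose $B$ large, then $\tau$ small, and finally $\kappa$ small. We write $o(1)$ for quantities that these last three choices make arbitrarily small. Constants in $O(\cdot)$ may depend on $A$, $\lambda$, and $B$.

Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,c_1/4]$ and $\zeta=A+2$ on $[c_1/2,\infty)$. Fix also $0\le\alpha\in C_c^\infty(0,1)$ with $\int\alpha=1$, and let $t_k=t_0+k\tau$.

\emph{Step 1: the construction.} We define a function $h$ successively on the intervals $[t_k,t_{k+1}]$.

In case (i), $h$ is a solution to \eqref{cnls} continuing $w$. In this case we put $\E=E(h)$ and $\mathcal P=J(h)$.

In case (ii), $h=v-Z$, where $v$ is a global Schwartz solution to \eqref{nls} and $Z$ is a free wave. We define $\E$ as in Lemma~\ref{pert} and put $\mathcal P=P(h)$. The first pair $(v,Z)$ comes from Proposition~\ref{real} with $T=t_0$, followed by a tiny change of data that makes $v$ global.

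Call the $k$-th step \emph{bad} if $\|h(t_k)\|_{H^1}>B$. On a bad step we do nothing, and the solution continues because it is global. Otherwise the step is \emph{good}. We then choose a maximum point $x_k$ of $\Phi_\lambda*|h(t_k)|^2$ and define
\[
V_k=\eta_k\,\alpha\bigl(\tfrac{t-t_k}\tau\bigr)\Phi_\lambda(x-x_k),\qquad\eta_k=2\lambda\zeta'\bigl(\lambda\Theta_\lambda(h(t_k))\bigr)\lesssim_A\lambda.
\]
This is the potential of a control. On $[t_k,t_{k+1})$ we let $h$ solve \eqref{cnls} with potential $V_k$. For small $\tau$ this solution exists and is $O(1)$ in $H^1$.

In case (ii) we must also update $(v,Z)$ after a good step. As long as $W(h)\le A'+1$, the local theory shows that the solution with data $v(0)$ and potential $V_k$ equals $h+Z+o(\tau)$ in $\Sigma$ on this step. We apply Proposition~\ref{real} to it with $T=t_{k+1}$, add the resulting wave to $Z$, and again make the solution global. There are at most $D_1/\tau+1$ steps below, and $\kappa$ is chosen last. Hence the jumps of $h$ sum to $o(1)$ in $\Sigma$, and $\|Z\|_*=o(1)$ from the current time up to $T_1$.

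Let $D(t)=\int_{t_0}^t(1+Y(h))\,ds$. We stop when $D$ reaches $D_1$, first completing the current step if it is good. Thus $t-t_0\le D\le D_1+1$ throughout. In case (ii) we argue under the bootstrap assumption $W(h)\le A'+1$.

\emph{Step 2: the modified energy.} Let $H=\E-\zeta(\lambda\Theta_\lambda(h))$, so that $H(t_0)\le-2+o(1)$. Write $\psi=\Phi_\lambda*|h|^2$.

On a good step, the local conservation laws for mass and momentum show that $\partial_t\psi$, $\partial_t\nabla\psi$, and $\partial_t^2\psi$ are $O(1)$. By \eqref{energy}, the change of energy over the step is
\[
\tfrac12\eta_k\int\alpha\bigl(\tfrac{t-t_k}\tau\bigr)\partial_t\psi(t,x_k)\,dt=\tfrac12\eta_k\bigl[\psi(t_{k+1},x_k)-\psi(t_k,x_k)\bigr]+O(\tau^2).
\]
By the choice of $x_k$, the bracket is at most the change of $\Theta_\lambda(h)$. By the choice of $\eta_k$, the quantity $H$ therefore increases by at most $O(\tau^2)$ over the whole step. Within the step it varies by $O(\tau)$.

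On a bad step, the local theory gives $\|\nabla h\|_{L^2}\gtrsim B$ at all times, since $\tau$ is small. The continuity equation then gives
\[
|\partial_t\psi|\lesssim_{A,\lambda}\|\nabla h\|_{L^2}+o(1)(1+Y)=o(1)(1+Y).
\]
Together with Lemma~\ref{pert}, this shows that $|\frac d{dt}H|=o(1)(1+Y)$.

Summing over all steps, we find that $H\le-1$ throughout. By Hardy's inequality,
\begin{equation}\label{Ebound}
\E\le A+1\qquad\text{and}\qquad\E\le-1+C_A\lambda Y.
\end{equation}

\emph{Step 3: the size of the perturbation.} If $\eta_k\neq0$, then $Y\gtrsim\Theta_\lambda(h)\gtrsim\lambda^{-1}$ on the whole step. These steps therefore have total length $\lesssim_A\lambda$. For critical $(q,r)$ we have $\|\Phi_\lambda\|_{L^{r/2}}^{q/2}\sim\lambda^{-2}$, so
\[
\sum_k\|V_k^{1/2}\|_{L_t^qL_x^r}^q\lesssim_A\lambda^{q/2}\cdot\lambda^{-2}\cdot\lambda=\lambda^{q/2-1}.
\]
This is small because $q>2$. In case (ii) the waves realizing the $V_k$ live on disjoint time intervals, up to $o(1)$ in $X$, so their sum obeys the same bound. Hence, for small $\lambda_0$, every stage of the construction lies in the allowed class.

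\emph{Step 4: the virial estimate.} Let $\Gamma=\Gamma_h$ in case (i) and $\Gamma=x$ in case (ii). On a good step,
\[
\int\Gamma\cdot\nabla V_k|h|^2=\int(\Gamma(x)-\Gamma(x_k))\cdot\nabla V_k|h|^2-\eta_k\alpha\,\Gamma(x_k)\cdot\nabla\psi(t,x_k).
\]
Since $\Gamma$ is $1$-Lipschitz, the first term is at most $C_A\lambda\Theta_\lambda(h)\le C_A\lambda Y$. The second term is $O(\tau)$, because $\nabla\psi(t_k,x_k)=0$ and $\eta_k\Gamma(x_k)=O(1)$. In case (ii) this last bound holds because $\jx^2\psi\lesssim_\lambda W(h)$, so that $x_k=O(1)$ whenever $\eta_k\neq0$.

Combining this with \eqref{virial}, \eqref{Jvirial}, Lemma~\ref{pert}, and \eqref{Ebound}, we obtain on every step
\[
\tfrac d{dt}\mathcal P\le-5-\tfrac14Y+C_A\lambda Y+o(1)(1+Y)\le-\tfrac18(1+Y).
\]
Thus $\mathcal P(t)\le A+1-D(t)/8$. In case (ii) we integrate $\frac d{dt}W=4\mathcal P+o(1)(1+Y)$ and use $D(t)\geq t-t_0$. This gives $W(h)\le A'$ and closes the bootstrap.

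At the stopping time, $\mathcal P\le-D_*(A')$ and $\E\le A'$. By Lemma~\ref{crit}, the solution blows up in finite time. But it is global by construction, which is the desired contradiction.
\end{proof}

\end{document}
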